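\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}
\parskip0.2cm

\title{Linearization of reductive symmetries of analytic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hauser and M\"uller proved that the automorphism group of an algebraic singularity has a maximal reductive subgroup, unique up to conjugation. We settle the general analytic case: such a subgroup exists for every complex analytic germ, and it remains maximal among the formal automorphisms. We deduce this from a convergence theorem for formal actions of compact groups along the leaves of a holomorphic singular foliation. The same theorem gives a convergent Levi decomposition for singular foliations, and their analytic linearization when the isotropy algebra is semisimple.
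\end{abstract}

\section{Introduction}

Let $\cO=\C\{x_1,\dots,x_n\}$, with maximal ideal $\m$, and let $\Diff$ be the group of germs of biholomorphisms of $(\C^n,0)$. A hat will denote the formal version of an object. By a {\it configuration} we mean a finite list
$$S=(I_1,\dots,I_p;\,f_1,\dots,f_q)$$
of ideals $I_i\subset\cO$ and functions $f_j\in\cO$. Its automorphism group $G(S)$ consists of the $\varphi\in\Diff$ which satisfy
\begin{equation}\label{eq:aut}
\varphi^*I_i=I_i,\qquad f_j\circ\varphi=f_j\qquad\mbox{for all } i,j.
\end{equation}
The same conditions define $\hat G(S)\subset\widehat\Diff$. The basic example is a single ideal $I$, that is, a germ of analytic space.

A subgroup of $\Diff$ (resp. $\widehat\Diff$) is called {\it reductive} if in some analytic (resp. formal) coordinates it is a reductive algebraic subgroup of $GL(n,\C)$, connected or not. Likewise, a subgroup of $\Aut(\cO/I)$ is reductive if it is induced by such a linear group in some minimal embedding. By the linearization theorem of Cartan and Kaup \cite{Ka}, this agrees with the usual definition by rational actions on jets.

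The group $G(S)$ is usually infinite-dimensional, and one wants to know whether it nevertheless has a Levi subgroup. J\"anich \cite{Ja} and Wall \cite{Wa} treated this question for finitely determined germs, and M\"uller \cite{Mu} for isolated singularities. For non-isolated singularities the main result is the following \cite{HM}.

{\bf Theorem (Hauser--M\"uller)}. {\it If $I$ is generated by algebraic power series, then $\Aut(\cO/I)$ contains a reductive subgroup into which every reductive subgroup can be conjugated.}

To our knowledge the case of an arbitrary analytic ideal has remained open. It is easy to construct a formal Levi subgroup, and Artin's theorem approximates each of its elements by a convergent automorphism. But these approximations do not form a group. One needs a single change of coordinates which does not depend on the group element. This is a nested approximation problem, and nested approximation fails for convergent series \cite{Ga}. We remove the algebraicity assumption (see Theorem \ref{thm:max} and Corollary \ref{cor:intrinsic}):

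\begin{thm}\label{thm:A}
For every configuration $S$, the group $G(S)$ contains a reductive subgroup $R$ with the following property. Every reductive subgroup of $G(S)$, resp. $\hat G(S)$, is conjugate in $G(S)$, resp. $\hat G(S)$, to a subgroup of $R$. The same holds for $\Aut(\cO/I)$, for every ideal $I\subset\m$.
\end{thm}

In particular, a germ which is formally weighted homogeneous is analytically so, whatever the signs of the weights. The formal structure theorem of Granger and Schulze for logarithmic vector fields \cite{GS1} also becomes convergent (Corollary \ref{cor:log}). They had proved convergence of the linearization for quasihomogeneous hypersurfaces \cite{GS2}.

A similar gap between the formal and analytic theories exists for singular foliations. Let $\Theta$ be the module of germs of holomorphic vector fields. A {\it singular foliation} will mean a submodule $F\subset\m\Theta$ closed under the Lie bracket. Cerveau \cite{Ce} proved a formal Levi decomposition for $F$, which was extended to neighborhoods of leaves in \cite{LR}. Convergence was known in special cases, notably when $F$ is the image of a Lie algebroid, by Zung's extension \cite{Zu1} of Conn's theorem \cite{Co}. (See \cite{MZ} for smooth Lie algebroids.) It holds in general (see Theorem \ref{thm:levi}):

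\begin{thm}\label{thm:B}
Let $F$ be a singular foliation, and $\fs$ a Levi subalgebra of the Lie algebra of its linear parts. Then $F$ contains $\fs$ in suitable analytic coordinates. If $F/\m F$ is semisimple, then $F$ is analytically linearizable.
\end{thm}

Our method has some resemblance to the way Dufour and Zung \cite{DZ} linearize analytic Nambu singularities of Type 1. They pass to a real form in which the linear model has compact leaves, blow up, and apply Reeb's stability theorem. We also pass to a compact real form and magnify the singular point. In our situation the compact orbits only lie inside the leaves, so Reeb's theorem does not apply, and we prove another stability statement (Lemma \ref{lem:stab}). Its proof adapts the averaging of almost homomorphisms of Grove, Karcher and Ruh \cite{GKR} (see also \cite{Zu2}). The new point is to carry along a path from the identity to each error term, and to shorten this path at every step. This keeps the corrections inside the automorphism group without any estimate for division by the ideals.

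Section \ref{s:prel} collects the formal tools. Section \ref{s:paths} constructs the paths, and Section \ref{s:conv} proves the convergence theorem. It is applied to singularities in Section \ref{s:sing} and to foliations in Section \ref{s:fol}.

\section{Preliminaries}\label{s:prel}

We use the following standard facts about finitely generated $\cO$-modules $M\subset N$. Completion is exact, $\hat M\cap N=M$, and $\hat M=\bigcap_k(\hat M+\m^k\hat N)$. By the Artin--Rees lemma, $\hat M\cap\m^k\hat N\subset\m\hat M$ for large $k$.

We also use two approximation theorems. Let $\Phi(x,y)=0$ be a system of convergent equations, and $\hat y(x)$ a formal solution with $\hat y(0)=0$. Then there are convergent solutions which agree with $\hat y$ to any given order (Artin \cite{Ar}). If a reductive group acts linearly on $x$ and on $y$, and $\hat y$ is equivariant, then they can be chosen equivariant (Bierstone--Milman \cite{BM}).

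Finally, a complex linear algebraic group is the semidirect product of its unipotent radical and a reductive {\it Levi subgroup}, into which every reductive subgroup can be conjugated (Mostow \cite{Mo}). A maximal compact subgroup of a reductive group is Zariski dense.

The {\it velocity} of a path $c_t$ in $\widehat\Diff$, with $C^1$ coefficients, is the formal vector field $(\partial_tc_t)\circ c_t^{-1}$. A Lie subalgebra $\fu\subset\m^2\hat\Theta$ will be called {\it closed} if $\fu=\bigcap_k(\fu+\m^k\hat\Theta)$.

\begin{lem}\label{lem:closed}
If $\fu$ is closed, then $\exp\fu$ is a group, and both $\fu$ and $\exp\fu$ are stable under coefficientwise limits. A path starting at the identity lies in $\exp\fu$ if and only if its velocity lies in $\fu$.
\end{lem}

{\it Proof}. The $k$-jets tangent to the identity form a unipotent Lie group, whose exponential map is a diffeomorphism. The $k$-jets of $\exp\fu$ form a closed connected subgroup of it, for which the statements are classical. Since $\fu$ is closed, membership in $\fu$ and in $\exp\fu$ can be tested on jets. $\Box$

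A {\it formal action} of a compact Lie group $K$ is a homomorphism $\rho:K\to\widehat\Diff$ with continuous coefficients. For $a$ in the Lie algebra $\fk$ of $K$, we write $\rho_*(a)$ for the formal vector field with flow $\rho(\exp ta)$. Integrals over $K$ are taken with the normalized Haar measure.

\begin{lem}\label{lem:conj}
Let $\fu$ be closed, and let $\rho,\sigma$ be formal actions of $K$. Suppose that $\rho$ preserves $\fu$ and that $\sigma(g)\in(\exp\fu)\rho(g)$ for all $g$. Then $\sigma=u\rho u^{-1}$ for some $u\in\exp\fu$.
\end{lem}

{\it Proof}. Put $\fu^k=\fu\cap\m^k\hat\Theta$, and suppose that $\sigma(g)\rho(g)^{-1}\in\exp\fu^k$ for all $g$. Its class $\beta(g)$ in the finite-dimensional $K$-module $\fu^k/\fu^{k+1}$ satisfies $\beta(gh)=\beta(g)+g\beta(h)$. Integration over $h$ gives $\beta(g)=\bar\beta-g\bar\beta$, where $\bar\beta=\int\beta$. Conjugating $\rho$ by the exponential of a lift of $\bar\beta$ therefore replaces $k$ by $k+1$. The product of these conjugations converges formally. $\Box$

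Let $F$ be a singular foliation. Put $F_0=F$, and for $j\geq1$ put
$$F_j=\m^jF,\qquad U_j=\exp\hat F_j,\qquad U=U_1.$$
We call $U$ the {\it inner group} of $F$. The fields of $F$ vanish at $0$, so they preserve $\m^j$, and hence $[\hat F_i,\hat F_j]\subset\hat F_{i+j}$. Thus $\hat F_j$ is a closed Lie algebra for $j\geq 1$, it is preserved by the flows of elements of $\hat F$, and $U_j$ is normal in $U$. Moreover
\begin{equation}\label{eq:exp}
v,v'\in\hat F,\quad v-v'\in\hat F_1\quad\Longrightarrow\quad\exp v\in U\exp v',
\end{equation}
because the path $\exp(tv)\circ\exp(-tv')$ has velocity $\exp(tv)_*(v-v')$.

\section{Convergent paths in the inner group}\label{s:paths}

The logarithm of a convergent element of $U$ usually diverges. The next statement is a substitute for it.

\begin{prop}\label{prop:path}
Let $c\in U$ be convergent. Then there is a path $c_s\in U$, $0\leq s\leq1$, with $c_0=\id$ and $c_1=c$, such that $c_s(x)$ is holomorphic in $(s,x)$ near $[0,1]\times\{0\}$.
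\end{prop}

{\it Proof}. Let $v_1,\dots,v_m$ generate $F$. For $t\in\C^m$, let $E(t,\cdot)$ be the time-one flow of $\sum t_iv_i$. (This is the map used in \cite{AS} to define path holonomy.) It is holomorphic near $(0,0)$, and $E(t,0)=0$, $E(0,x)=x$. For an $m$-tuple $t=(t_i(x))$ of elements of $\hat\m$, put
$$c^t(x)=E(t(x),x).$$
This is a formal diffeomorphism tangent to the identity. Since $\partial_sc^{st}(x)=\sum t_i(x)\,v_i(c^{st}(x))$, the path $s\mapsto c^{st}$ has velocity
\begin{equation}\label{eq:vel}
\sum_i\big(t_i\circ(c^{st})^{-1}\big)\,v_i\ \in\ \hat F_1 .
\end{equation}
So this path lies in $U$.

We first show that $c=c^t$ for some formal $t$. Suppose that $c\in U_j\,c^t$, which holds for $j=1$ and $t=0$. Write $c=\exp(w)\circ c^t$, where $w=\sum\tau_iv_i$ and $\tau_i\in\hat\m^j$. Since $E(t,0)=0$, the maps $c^{s(t+\tau)}$ and $c^{st}$ agree modulo $\m^{j+1}$, and so do their inverses. Also $\tau_i\circ(c^{s(t+\tau)})^{-1}\equiv\tau_i$ modulo $\m^{j+1}$. By (\ref{eq:vel}), the velocities of $c^{s(t+\tau)}$ and $c^{st}$ differ by $w$ modulo $\hat F_{j+1}$.

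Now $w$ is central in $\hat F_1/\hat F_{j+1}$. Hence the paths $c^{s(t+\tau)}$ and $\exp(sw)\circ c^{st}$ have the same velocity modulo $\hat F_{j+1}$. By Lemma \ref{lem:closed}, applied to their quotient, they agree modulo $U_{j+1}$. At $s=1$ this gives $c\in U_{j+1}\,c^{t+\tau}$. Letting $j\to\infty$, we obtain the required formal $t$.

Thus the convergent equation $E(t,x)=c(x)$ has a formal solution $t(x)$ vanishing at $0$. By Artin's theorem it has a convergent one, and we take $c_s=c^{st}$. $\Box$

\section{Convergence of compact group actions}\label{s:conv}

\begin{thm}\label{thm:main}
Let $F$ be a singular foliation with inner group $U$. Let $\rho$ be a formal action of a compact Lie group $K$ which preserves $\hat F$, and let $\lambda$ be its linear part. Assume that:

i) $\rho_*(\fk)\subset\hat F$;

ii) every connected component of $K$ has an element $g$ such that $U\rho(g)$ contains a convergent diffeomorphism.

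Then there are $u\in U$ and $\Psi\in\Diff$, tangent to the identity, such that
$$u\,\rho(g)\,u^{-1}=\Psi^{-1}\lambda(g)\,\Psi\qquad\mbox{for all } g\in K .$$
\end{thm}

Condition ii) is automatic when $K$ is connected. Choose a Hermitian norm on $\C^n$ which is invariant under $\lambda$. Let $B_r$ be the ball of radius $r$, and $|\cdot|_r$ the supremum norm on it. We often write $g$ for $\lambda(g)$, and we put $g\cdot a=g\circ a\circ g^{-1}$.

\begin{define}\label{def:approx}
Let $\fu$ be a closed Lie algebra. A family $\varphi_g\in\Diff$, $g\in K$, is an {\bf $(r,\epsilon)$-action modulo $\fu$} if each $\varphi_g$ preserves $\fu$, and:

a) $\varphi_g=(\id+a_g)\circ g$, where $a_g$ is holomorphic on $B_r$, vanishes to second order at $0$, is Borel in $g$, and satisfies $|a_g|_r\leq\epsilon$;

b) for all $g,h$ there is a $C^1$ path $c_t$ of holomorphic maps on $B_r$, whose Taylor series lie in $\exp\fu$, such that $c_0=\id$, $c_1=\varphi_g\varphi_h\varphi_{gh}^{-1}$ near $0$, and $|\partial_tc_t|_r\leq\epsilon$.
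\end{define}

No regularity of the paths with respect to $(g,h)$ is required. The theorem rests on the following stability property.

\begin{lem}\label{lem:stab}
There is $\epsilon_0>0$, depending only on $n$, with the following property. For every $(2,\epsilon_0)$-action modulo $\fu$ there is $\Psi\in\Diff$, tangent to the identity, such that $\Psi^{-1}g\Psi\in(\exp\fu)\varphi_g$ for all $g$.
\end{lem}

{\it Proof of Lemma \ref{lem:stab}}. For a $C^1$ family $a_t$, $0\le t\le 1$, of holomorphic maps, put $\|a\|_r=\sup_t(|a_t|_r+|\partial_ta_t|_r)$. Suppose that $\|a\|_r,\|b\|_r\leq\eta$ and that $\eta/\delta$ is small. Cauchy's inequalities give, on $B_{r-\delta}$,
\begin{equation}\label{eq:calc}
\begin{array}{rcl}
(\id+a)\circ(\id+b)&=&\id+a+b+R_1,\\
(\id+a)^{-1}&=&\id-a+R_2,\\
\exp a&=&\id+a+R_3,
\end{array}
\end{equation}
with $\|R_i\|_{r-\delta}\leq C\eta^2/\delta$. Here $\exp a$ is the time-one flow, taken for each $t$.

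Start with an $(r,\epsilon)$-action modulo $\fu$, where $1\leq r\leq2$. In the next three steps, $O(\epsilon^k)$ denotes a term bounded by $C\delta^{-N}\epsilon^k$ on $B_{r-C\delta}$. For terms which depend on $t$, the bound is in the norm $\|\cdot\|$ unless stated otherwise. The constants $C,N$ depend only on $n$, and they are increased finitely many times. We assume that $C\delta\leq1/2$ and $\epsilon\leq\delta^N/C$.

\underline{Step 1: shortening a path}. Let $c_t=\id+O(\epsilon)$ be a path in $\exp\fu$ with $c_0=\id$. Its velocity $w_t$ is holomorphic and lies in $\fu$. It equals $\partial_tc_t+O(\epsilon^2)$ in the supremum norm. Hence $W_t=\int_0^tw_s\,ds$ lies in $\fu$, and
\begin{equation}\label{eq:near}
c_t-\id=W_t+O(\epsilon^2).
\end{equation}
The path
$$\tilde c_t=\exp(tW_1)\circ\exp(-W_t)\circ c_t$$
lies in $\exp\fu$ and has the same ends as $c_t$. By (\ref{eq:calc}) and (\ref{eq:near}), it equals $\id+tW_1+O(\epsilon^2)$. So if $c_1=\id+O(\epsilon^2)$, then $W_1=O(\epsilon^2)$ and $\tilde c_t=\id+O(\epsilon^2)$.

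\underline{Step 2: correcting the maps}. By (\ref{eq:calc}),
\begin{equation}\label{eq:defect}
\varphi_g\varphi_h\varphi_{gh}^{-1}=\id+a_g+g\cdot a_h-a_{gh}+O(\epsilon^2).
\end{equation}
Fix a ball $B_{r-C\delta}$ on which (\ref{eq:near}) and (\ref{eq:defect}) hold for all $g,h$. Consider the Hilbert space of square integrable holomorphic vector fields on this ball. Those whose Taylor series lies in $\fu$ form a closed subspace, by Lemma \ref{lem:closed}. Let $P$ be the orthogonal projection onto this subspace. By (\ref{eq:near}) and (\ref{eq:defect}),
$$(1-P)(a_g+g\cdot a_h-a_{gh})=O(\epsilon^2)\quad\mbox{in the $L^2$ norm.}$$
Integrate over $h$, and put
$$\bar a=\int_Ka_h\,dh,\qquad z_g=a_g+g\cdot\bar a-\bar a,\qquad y_g=Pz_g .$$
Then $y_g$ lies in $\fu$ and is Borel in $g$. We have $z_g-y_g=O(\epsilon^2)$ in $L^2$, and hence in the supremum norm on a smaller ball, by the mean value inequality. In particular $y_g=O(\epsilon)$. Define
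$$\psi=\id-\bar a,\qquad\fu'=\psi_*\fu,\qquad\varphi'_g=\psi\circ\exp(-y_g)\circ\varphi_g\circ\psi^{-1}.$$
The map $\varphi'_g$ preserves $\fu'$ and has linear part $g$. By (\ref{eq:calc}),
\begin{equation}\label{eq:new}
\varphi'_g\circ g^{-1}=\id-\bar a-y_g+a_g+g\cdot\bar a+O(\epsilon^2)=\id+O(\epsilon^2).
\end{equation}

\underline{Step 3: correcting the paths}. Let $c_t$ be the path attached to $(g,h)$, and put
$$d_t=\psi\circ\exp(-ty_g)\circ\big(\varphi_g\exp(-ty_h)\varphi_g^{-1}\big)\circ c_t\circ\exp(ty_{gh})\circ\psi^{-1}.$$
This path lies in $\exp\fu'$. It satisfies $d_0=\id$, $d_1=\varphi'_g\varphi'_h(\varphi'_{gh})^{-1}$ and $d_t=\id+O(\epsilon)$. By (\ref{eq:new}), $d_1=\id+O(\epsilon^2)$. Step 1 therefore replaces it by a path with the same ends which is $\id+O(\epsilon^2)$. We have shown that $\varphi'$ is an $(r-C\delta,\,C\delta^{-N}\epsilon^2)$-action modulo $\fu'$.

Now iterate, with $r_j=1+2^{-j}$ and $\delta_j=2^{-j-1}/C$. The errors satisfy $\epsilon_{j+1}=C'2^{Nj}\epsilon_j^2$ for a constant $C'$. The numbers $e_j=C'2^{N(j+1)}\epsilon_j$ then satisfy $e_{j+1}=e_j^2$. So if $\epsilon_0$ is small enough, the smallness assumption holds at every step, $\epsilon_j\to0$, and $\sum\epsilon_j<1/2$.

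Since $|\psi_j-\id|_1\leq\epsilon_j$, the maps $\Psi_j=\psi_{j-1}\circ\dots\circ\psi_0$ converge uniformly on $B_{1/2}$. The limit $\Psi$ is tangent to the identity. If $\varphi^{(j)}$ is the $j$-th family, then by construction
$$\Psi_j^{-1}\varphi_g^{(j)}\Psi_j\in(\exp\fu)\varphi_g .$$
The left-hand side converges coefficientwise to $\Psi^{-1}g\Psi$, and Lemma \ref{lem:closed} finishes the proof. $\Box$

{\it Proof of Theorem \ref{thm:main}}. Since $\rho$ preserves $\hat F$, it preserves $\hat F_1$ and normalizes $U$. We will construct an approximate action modulo $\fu=\hat F_1$.

We have $F/F_1=\hat F/\hat F_1$. By i), there is therefore a real linear map $v:\fk\to F$ with $v(a)-\rho_*(a)\in\hat F_1$. By (\ref{eq:exp}), the convergent map $\exp v(a)$ lies in $U\rho(\exp a)$. The exponential map of $K$ is onto the identity component. Together with ii), this shows that every coset $U\rho(g)$ contains a convergent map.

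Let $Q\subset\fk$ be a closed ball around $0$, contained in an open ball $Q'$ on which $\exp$ is a diffeomorphism. Cover $K$ by finitely many sets $g_i\exp Q$. Choose convergent maps $\phi_i\in U\rho(g_i)$, and put
$$\Phi_i(a)=\phi_i\circ\exp v(a)\ \in\ U\rho(g_i\exp a).$$
For $g\in K$, take the first $i$ such that $g=g_i\exp a$ with $a\in Q$, and put $\varphi_g=\Phi_i(a)$. These maps are holomorphic and uniformly bounded on a common ball, and they are Borel in $g$. They preserve $\fu$ and have linear part $g$.

Next we construct the paths. Fix $i,j,l$, and consider the compact set
$$\Gamma=\{(a,b)\in Q\times Q:\ g_i\exp(a)\,g_j\exp(b)\in g_l\exp Q\}.$$
Near $\Gamma$ this product equals $g_l\exp d$, where $d\in Q'$ is a smooth function of $(a,b)$. The convergent map
$$D(a,b)=\Phi_i(a)\,\Phi_j(b)\,\Phi_l(d)^{-1}$$
belongs to $U$ and depends smoothly on $(a,b)$. Given $\gamma_0\in\Gamma$, Proposition \ref{prop:path} provides a path $c^0_t$ from $\id$ to $D(\gamma_0)$. For $\gamma$ close to $\gamma_0$, the path
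$$D(\gamma_0+t(\gamma-\gamma_0))\circ D(\gamma_0)^{-1}\circ c_t^0$$
joins $\id$ to $D(\gamma)$ in $U$. It is holomorphic on a ball independent of $\gamma$, and its $t$-derivative is uniformly bounded there. By compactness, all the maps $\varphi_g\varphi_h\varphi_{gh}^{-1}$ are joined to $\id$ by paths in $U$ which are holomorphic on a common ball and have uniformly bounded $t$-derivatives.

The maps $\varphi_g-g$ and these $t$-derivatives vanish to second order at $0$. Conjugate everything, including $\fu$, by the dilation $x\mapsto\kappa x$. On $B_2$ these terms become bounded by a constant times $\kappa$, so for small $\kappa$ we get a $(2,\epsilon_0)$-action. Apply Lemma \ref{lem:stab} and undo the dilation. We obtain $\Psi$ such that $\sigma(g)=\Psi^{-1}g\Psi$ lies in $U\varphi_g=U\rho(g)$ for all $g$. By Lemma \ref{lem:conj}, $\sigma=u\rho u^{-1}$ with $u\in U$. $\Box$

Condition i) cannot be dropped, as the classical equation of Euler shows.

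{\bf Example}. Let $F$ be generated by $v=x^2\partial_x+(y-x)\partial_y$. The divergent series $\hat y=\sum_{k\geq1}(k-1)!\,x^k$ is the only formal solution of $x^2y'=y-x$. With $z=y-\hat y(x)$ we have $v=x^2\partial_x+z\partial_z$, so the rotations of $z$ form a formal circle action which preserves $\hat F$. Suppose that an analytically linearizable action with the same linear part preserved $F$. Averaging $v$ would give an invariant generator of $F$. This generator would be tangent to the curve of fixed points, which is the graph of a convergent function $y(x)$. That function would solve Euler's equation, which is impossible.

\section{Reductive automorphisms of analytic singularities}\label{s:sing}

\begin{thm}\label{thm:max}
Let $S$ be a configuration, and let $A\subset GL(n,\C)$ be the group of linear parts of $\hat G(S)$.

a) The group $A$ is algebraic, and it is also the group of linear parts of $G(S)$.

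b) Let $R$ be a Levi subgroup of $A$. After an analytic change of coordinates tangent to the identity, the linear group $R$ is contained in $G(S)$.

c) Every reductive subgroup of $G(S)$, resp. $\hat G(S)$, is conjugate in $G(S)$, resp. $\hat G(S)$, to a subgroup of $R$.
\end{thm}

{\it Proof}. a) The $k$-jets which satisfy (\ref{eq:aut}) modulo $\m^{k+1}$ form an algebraic group $A_k$. For fixed $k$, the images of the groups $A_l$ in $A_k$ form a decreasing sequence of algebraic subgroups, which stabilizes at some group $A'_k$. The maps $A'_{k+1}\to A'_k$ are onto, with unipotent kernels, and $\hat G(S)$ is their inverse limit. In particular $A=A'_1$ is algebraic.

Let $h_i$ be a column of generators of $I_i$. Since $\cO$ and $\hat\cO$ are Noetherian, an automorphism which maps an ideal into itself maps it onto itself. So (\ref{eq:aut}) is equivalent to the system
$$h_i\circ\varphi=M_ih_i,\qquad f_j\circ\varphi=f_j,$$
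in the unknowns $\varphi$ and the matrices $M_i$. By Artin's theorem, every element of $\hat G(S)$ agrees to any given order with an element of $G(S)$.

b) By Mostow's theorem, $R$ lifts successively to each $A'_k$. This gives a homomorphism $\rho:R\to\hat G(S)$ whose linear part is the inclusion. We restrict it to a maximal compact subgroup $K\subset R$. Put
$$F=\{v\in\m\Theta:\ v(I_i)\subset I_i,\ v(f_j)=0\ \mbox{ for all } i,j\}.$$
This is a singular foliation. It is the kernel of an $\cO$-linear map between finitely generated modules, so $\hat F$ consists of the formal fields which satisfy the same conditions. Hence $\rho$ preserves $\hat F$, condition i) of Theorem \ref{thm:main} holds, and $U\subset\hat G(S)$.

If $c\in\hat G(S)$ is tangent to the identity, then the derivation
$$\log c=\sum_{k\geq1}\frac{(-1)^{k-1}}{k}(c^*-1)^k$$
preserves the ideals $\hat I_i$ and kills the $f_j$. Thus the kernel of $\hat G(S)\to A$ is $\exp(\hat F\cap\m^2\hat\Theta)$. By the Artin--Rees lemma, every element of $\hat G(S)$ which agrees with the identity to a high enough order lies in $U$. The approximation in a) now gives condition ii).

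By Theorem \ref{thm:main}, the convergent maps $\Psi^{-1}g\Psi$, $g\in K$, belong to $\hat G(S)$, and hence to $G(S)$. In the coordinates given by $\Psi$, the linear group $K$ preserves $S$. So does its Zariski closure $R$, since invariance can be tested on jets.

c) Write the given subgroup as $\theta H\theta^{-1}$, where $H\subset A$ is reductive and $\theta$ is tangent to the identity. By a) and Mostow's theorem, after a conjugation in $G(S)$ we may assume that $H\subset R$. Let $L$ be a maximal compact subgroup of $H$. Apply Lemma \ref{lem:conj} to the actions $g\mapsto g$ and $g\mapsto\theta g\theta^{-1}$ of $L$, with $\fu=\hat F\cap\m^2\hat\Theta$. We get $u\in\hat G(S)$, tangent to the identity, with $ugu^{-1}=\theta g\theta^{-1}$ for all $g\in L$. By density this holds for all $g\in H$, which settles the formal case.

Suppose now that $\theta$ converges. The formal map $\chi=\theta^{-1}u$ commutes with $H$. The ideals $I_i$ and $\theta^*I_i$ are $H$-invariant. Averaging over $L$ a linear section of $I_i\to I_i/\m I_i$, we can choose the column of generators $h_i$ to be an equivariant map to a representation of $H$. Choose generators $h'_i$ of $\theta^*I_i$ in the same way. Since $\theta\chi\in\hat G(S)$, we have
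$$h'_i\circ\chi=M_ih_i,\qquad f_j\circ\theta\circ\chi=f_j$$
for some formal matrices $M_i$, and averaging over $L$ makes them equivariant. By the theorem of Bierstone and Milman, this system has a convergent equivariant solution $(\chi',M_i')$ with $\chi'$ tangent to the identity. Then $\theta\chi'$ belongs to $G(S)$ and conjugates $H$ to $\theta H\theta^{-1}$. $\Box$

\begin{cor}\label{cor:intrinsic}
For every ideal $I\subset\m$, the group $\Aut(\cO/I)$ has a reductive subgroup $R$ into which every reductive subgroup can be conjugated. The group $R$ has the same property in $\Aut(\hat\cO/\hat I)$.
\end{cor}

{\it Proof}. Take a minimal embedding, so that $I\subset\m^2$, and let $S=(I)$. The map $G(S)\to\Aut(\cO/I)$ is onto, and it is injective on $R$. Two minimal embeddings differ by an element of $\Diff$. So every reductive subgroup of $\Aut(\cO/I)$ is the image of a reductive subgroup of $G(S)$, and Theorem \ref{thm:max} applies. The formal case is identical. $\Box$

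This completes the proof of Theorem \ref{thm:A}. Taking tori in $A$, we get two normal form statements.

\begin{cor}\label{cor:PD}
Let $v$ be a formal or convergent vector field vanishing at $0$, whose linear part has eigenvalues $\mu_1,\dots,\mu_n$. Suppose that $v$ preserves the ideals $I_i\subset\cO$ and kills the functions $f_j\in\cO$. Give the monomial $x^\alpha$ the weight $\sum\alpha_k\mu_k$. Then, in suitable analytic coordinates, each $f_j$ contains only monomials of weight $0$, and each $I_i$ is generated by series whose monomials all have the same weight.
\end{cor}

{\it Proof}. The linear part of $v$ belongs to the Lie algebra of the algebraic group $A$, and so does its semisimple part. The latter is tangent to a torus $T\subset A$, and $T$ lies in a Levi subgroup. Apply Theorem \ref{thm:max} b), diagonalize $T$, and choose equivariant generators as in the proof of c). $\Box$

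{\it Remark}. No condition on resonances or small divisors is needed here. The corollary normalizes the invariant ideals and first integrals of $v$. It does not normalize $v$ itself, whose Poincar\'e--Dulac normalization may diverge.

\begin{cor}\label{cor:log}
Let $I\subset\cO$ be an ideal, and let $F$ be the module of vector fields which vanish at $0$ and preserve $I$. In suitable analytic coordinates, $F$ has a minimal system of generators $\sigma_1,\dots,\sigma_s,\nu_1,\dots,\nu_r$ with the following properties. The $\sigma_i$ are linear and diagonal with integer eigenvalues. The $\nu_j$ have nilpotent linear parts, and $[\sigma_i,\nu_j]\in\mathbb Z\,\nu_j$. The ideal $I$ is generated by common eigenvectors of the $\sigma_i$.
\end{cor}

{\it Proof}. By Theorem \ref{thm:max}, we may assume that a maximal torus $T$ of $A$ is diagonal and preserves $I$. Let the $\sigma_i$ be an integral basis of its Lie algebra. The linear parts of $F$ lie in the Lie algebra of $A$. In that Lie algebra, the vectors of non-zero $T$-weight are nilpotent, and the zero weight space is the direct sum of the Lie algebra of $T$ and an ideal of nilpotent elements. So the classes of the $\sigma_i$ can be completed to a basis of $F/\m F$ by weight vectors with nilpotent linear parts. Lift these to weight vectors of $F$ by averaging over the compact torus, and apply Nakayama's lemma. The generators of $I$ are obtained in the same way. $\Box$

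\section{Linearization of singular foliations}\label{s:fol}

\begin{thm}\label{thm:levi}
Let $F$ be a singular foliation, and let $\fs$ be a Levi subalgebra of the Lie algebra of linear parts of $F$. After an analytic change of coordinates tangent to the identity, the linear vector fields of $\fs$ belong to $F$. If $F/\m F$ is semisimple, then they generate $F$.
\end{thm}

{\it Proof}. The Lie algebras $\hat F/(\hat F\cap\m^k\hat\Theta)$, $k\geq2$, are finite-dimensional, and each is an abelian extension of the previous one. By Levi's theorem, $\fs$ lifts successively to all of them, and hence to $\hat F$. This is Cerveau's formal decomposition.

Let $K$ be the simply connected group of a compact real form of $\fs$. Integrating the lift on each jet space gives a formal action $\rho$ of $K$ with $\rho_*(\fk)\subset\hat F$. Since $K$ is connected, $\rho$ preserves $\hat F$ and satisfies the conditions of Theorem \ref{thm:main}. The generating fields of $u\rho u^{-1}=\Psi^{-1}\lambda\Psi$ lie in $\hat F$ and converge, so they lie in $F$. In the coordinates given by $\Psi$ they are linear, and their complex span is $\fs$.

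The kernel of the map from $F/\m F$ to the linear parts is $(F\cap\m^2\Theta)/\m F$. This ideal is nilpotent, by the Artin--Rees lemma. If $F/\m F$ is semisimple, the ideal is therefore zero and $\fs$ maps onto $F/\m F$. By Nakayama's lemma, $\fs$ generates $F$. $\Box$

{\it Remark}. Let $\Pi$ be a holomorphic Nambu tensor of order $q\geq3$ with a nondegenerate singular point of Type 1, in the sense of \cite{DZ}. Its Hamiltonian vector fields generate a singular foliation, whose linear parts form the algebra $\mathfrak{so}(q+1,\C)$ acting on $q+1$ of the variables. By Theorem \ref{thm:levi}, these rotations are tangent to the leaves in suitable analytic coordinates. Their generic orbits have dimension $q$, so $\Pi$ is a meromorphic multiple of its linear part. The factor is a unit, because the linear part vanishes only in codimension $q+1$. This recovers the complex case of \cite[Theorem 5.1 b)]{DZ}.

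\end{document}
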